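\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\pf}{\noindent\textit{Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{PATCHWORKS FAR FROM ALGEBRAIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Viro's combinatorial patchworking makes sense for any lattice triangulation, and gives an algebraic hypersurface when the triangulation is convex. Itenberg and Shustin asked how far from algebraic the result can be in general. For every $n\ge3$ we construct primitive patchworks of degree $d$ in $\RR P^n$ which are isotopic to no real algebraic hypersurface of degree less than $c\,d^{n/2}$. For $n\ge5$, even the homotopy type of a patchwork may require degree $c\,d^{n/(n-1)}/\log d$. Conversely, every patchwork is isotopic to an algebraic hypersurface of degree $O(d^n\log d)$.
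\end{abstract}

\section{Introduction}

Most known constructions of real algebraic hypersurfaces with prescribed topology rely on Viro's patchworking \cite{V}. Its combinatorial version starts from a triangulation $\tau$, with integer vertices, of the simplex
$$\Delta_d=\{x\in\RR^n:\ x_i\ge0,\ x_1+\dots+x_n\le d\},$$
and from a sign at each vertex. It returns a piecewise linear hypersurface of $\RR P^n$, called a \emph{$T$-hypersurface of degree $d$}. Both $\tau$ and the hypersurface are called \emph{primitive} if all $n$-simplices of $\tau$ have volume $1/n!$.

Viro's theorem states that this hypersurface is isotopic to a nonsingular real algebraic hypersurface of degree $d$, provided that $\tau$ is \emph{convex}, that is, cut out by a convex piecewise linear function. The construction itself never uses this hypothesis.

Much of the theory survives without it. Itenberg and Shustin proved that arbitrary $T$-curves are pseudoholomorphic \cite{IS1}. In any dimension, they showed that a $T$-hypersurface is the real part of an almost complex manifold having the homology of an algebraic hypersurface of degree $d$, and that it satisfies the generalized Harnack inequality and the Gudkov--Rokhlin congruence \cite{IS2}. Brugall\'e, L\'opez de Medrano and Rau bounded the Betti numbers of all primitive $T$-hypersurfaces by sums of Hodge numbers \cite{BLR}. Convexity can be dropped altogether for curves of small degree \cite{DW} and for trigonal curves \cite{BB1}.

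In the other direction, Bertrand and Brugall\'e \cite{BB2} patchworked curves whose position with respect to a pencil of lines is not algebraic. Orevkov found pseudoholomorphic curves with non-algebraic complex orientations \cite{O1}, and recently a $T$-quartic whose position with respect to the coordinate axes is not algebraic \cite{O2}. These examples concern curves with some additional structure, and they exclude algebraic curves of the same degree or bidegree.

\medskip
In the introduction of \cite{IS2}, Itenberg and Shustin ask whether every patchwork is isotopic, or at least homeomorphic, to an algebraic hypersurface of the same degree. More generally, they ask how far combinatorial hypersurfaces are from algebraic ones. In this paper we show that from dimension three on, the loss of convexity cannot be made up for by multiplying the degree by any constant. Throughout, $c$ and $C$ denote positive constants which depend only on $n$ and may change from line to line.

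\begin{thm}\label{main}
Let $n\ge3$. For every sufficiently large $d$ there is a primitive $T$-hypersurface $H\subset\RR P^n$ of degree $d$ with the following property. If a homeomorphism of $\RR P^n$ maps $H$ onto a real algebraic hypersurface of degree $D$, singular or not, then
$$D\ge c\,d^{n/2}.$$
\end{thm}

In particular, some $T$-surfaces of degree $d$ in $\RR P^3$ are not algebraic in any degree below $c\,d^{3/2}$. In higher dimensions a polynomial gap remains when one forgets the embedding.

\begin{thm}\label{homotopy}
Let $n\ge5$. For every sufficiently large $d$ there is a $T$-hypersurface of degree $d$ in $\RR P^n$ with a connected component $M$ having the following property. If $M$ is homotopy equivalent to a component of a nonsingular real algebraic hypersurface of degree $D$ in $\RR P^n$, then
$$D\ge c\,d^{n/(n-1)}/\log d.$$
\end{thm}

Finally, the exponent in Theorem \ref{main} is optimal up to a factor of two.

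\begin{thm}\label{upper}
Every $T$-hypersurface of degree $d\ge2$ in $\RR P^n$ is isotopic to a nonsingular real algebraic hypersurface of degree at most $Cd^n\log d$.
\end{thm}

The idea of the main theorem is that a non-convex triangulation can be adapted to unrelated bases of $\ZZ^n$ in disjoint regions, even if these regions are linked. In each region we choose a basis whose simplices are so flat that about $d^n$ parallel components of the complement of $H$ can be stacked there. The patchwork is built in Proposition \ref{construction}, and Proposition \ref{obstruction} gives the algebraic obstruction. Theorems \ref{homotopy} and \ref{upper} are proved in Sections \ref{sec:hom} and \ref{sec:up}.

\section{Lattice triangulations}

We first recall the definition of a $T$-hypersurface. Identify $\Delta_d$ with the simplex $\{x_i\ge 0,\ x_0+\dots+x_n=d\}$ of $\RR^{n+1}$, and hence with a subset of $\RR P^n$. Reflecting $\tau$ in the coordinate hyperplanes gives a triangulation of $\{\sum|x_i|=d\}$. The signs $s(v)=\pm1$ are extended by
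$$s(\epsilon_0v_0,\dots,\epsilon_nv_n)=\epsilon_0^{v_0}\cdots\epsilon_n^{v_n}s(v),\qquad\epsilon_i=\pm1.$$
Let $\varphi:\RR^{n+1}\to\RR$ be linear on the cone over each simplex and equal to $s$ at the vertices. Then $\varphi(-x)=(-1)^d\varphi(x)$, and the $T$-hypersurface is $\{\varphi=0\}\subset\RR P^n$. Homology and cohomology always have coefficients in $\ZZ/2$.

\medskip
A basis $B=(v_1,\dots,v_n)$ of $\ZZ^n$ defines coordinates $t_1,\dots,t_n$ on $\RR^n$. The hyperplanes $t_i\in\ZZ$ and $t_i-t_j\in\ZZ$ cut out a primitive triangulation $F(B)$ of $\RR^n$, the \emph{Freudenthal triangulation}. Its simplices are spanned by the sets of vertices of a unit cube of $B$ which are chains for the coordinatewise order. Any two bases are connected by a sequence of \emph{elementary moves}: a permutation of the vectors, the replacement of $v_1$ by $-v_1$, or the replacement of $(v_1,v_2)$ by $(-v_1,v_1+v_2)$.

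A triangulation $\tau$ of $\Delta_d$ \emph{agrees with $F(B)$ on a set $X$} if every simplex of $F(B)$ meeting $X$ belongs to $\tau$. These are then all the simplices of $\tau$ which meet $X$. To \emph{modify $\tau$ inside a set $Y$} means to retriangulate, by primitive simplices, a subcomplex contained in $Y$, without changing the triangulation of its boundary.

\begin{lemma}\label{move}
Let $B'$ be obtained from $B$ by an elementary move, and fix a norm in which the vectors of $B$ have length at most $r$. Suppose that $\tau$ agrees with $F(B)$ on the closed $2nr$-neighborhood $Y$ of a set $X$. Then $\tau$ can be modified inside $Y$, with new simplices of diameter at most $nr$, so as to agree with $F(B')$ on $X$.
\end{lemma}

\pf A permutation does not change $F(B)$. For a change of sign, let $\mathcal P$ be the subdivision of $\RR^n$ into unit cubes of $B$. For the third move, note that $(v_1,v_2)$ and $(-v_1,v_1+v_2)$ have the same Freudenthal triangulation of the plane they span, with edge vectors $\pm v_1,\pm v_2,\pm(v_1+v_2)$. In this case let $\mathcal P$ be the product of this triangulation with the cubical subdivision given by $v_3,\dots,v_n$. In both cases $F(B)$ and $F(B')$ refine $\mathcal P$, and the cells of $\mathcal P$ are products of primitive simplices, of diameter at most $nr$.

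Any total order on $\ZZ^n$ defines a \emph{pulling triangulation} of $\mathcal P$: by induction on the dimension, each cell is triangulated as the cone from its first vertex over the facets not containing this vertex. It is primitive, because each vertex of a cell is at lattice distance at most $1$ from each facet of that cell (see \cite{St,HPPS}).

Each cell of $\mathcal P$ has a least vertex for the coordinatewise order of $B$. This vertex can be added to any chain in the cell, so $F(B)$ triangulates the cell as a cone from it. Hence $F(B)$ is the pulling triangulation for the lexicographic order of $B$. The same holds for $B'$.

Let $A$ be the set of vertices of the $n$-cells meeting $X$, and let $W\subset Y$ be the union of the $n$-cells having a vertex in $A$. Order $\ZZ^n$ by listing first the points of $A$, lexicographically for $B'$, and then the other points, lexicographically for $B$. The resulting pulling triangulation equals $F(B')$ on the cells meeting $X$. It equals $F(B)$ on the cells with no vertex in $A$, and so on $\partial W$. We use it to replace $\tau$ on $W$.\qed

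Identify $\ZZ^n$ with the ring of integers of a totally real number field of degree $n$. The real embeddings of the field extend to linear coordinates $y_1,\dots,y_n$ on $\RR^n$, and
\begin{equation}\label{norm}
|y_1(p)\cdots y_n(p)|\ge1\qquad\text{for all }p\in\ZZ^n\setminus\{0\}.
\end{equation}
A \emph{weight} is a vector $a\in\ZZ^n$ with $\sum a_i=0$. It defines the norm
$$\|x\|_a=\max_i2^{-a_i}|y_i(x)|.$$
We write $e_1,\dots,e_n$ for the standard basis of $\ZZ^n$.

\begin{lemma}\label{step}
There are a constant $C_0$ and Freudenthal triangulations $F_a$, indexed by the weights, with the following properties.
\begin{itemize}
\item $F_0$ restricts to a triangulation of $\Delta_d$ for every $d$.
\item The simplices of $F_a$ have diameter at most $C_0$ for $\|\cdot\|_a$.
\item Let $\max|a_i-a'_i|\le n$, and suppose that $\tau$ agrees with $F_a$ on the closed $C_0$-neighborhood $Y$ of a set $X$ for $\|\cdot\|_a$. Then $\tau$ can be modified inside $Y$, with new simplices of diameter at most $C_0$ for $\|\cdot\|_a$, so as to agree with $F_{a'}$ on $X$.
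\end{itemize}
\end{lemma}

\pf The volume of the unit ball of $\|\cdot\|_a$ does not depend on $a$, and by (\ref{norm}) every nonzero integer vector has norm at least $1$. By Minkowski's second theorem all successive minima are at most $C$. Hence $\ZZ^n$ has a basis $B_a$ of vectors with $\|v\|_a\le C$ (see \cite[Chapters V and VIII]{Ca}). Put $F_a=F(B_a)$. For $a=0$ we choose $B_0=(e_1,e_2-e_1,\dots,e_n-e_{n-1})$, in whose coordinates $\Delta_d=\{d\ge t_1\ge\dots\ge t_n\ge0\}$. This gives the first two properties.

If $\max|a_i-a_i'|\le n$, the vectors of both $B_a$ and $B_{a'}$ satisfy $\|v\|_a\le C$, so the determinant of any $n$ of them is bounded. By Cramer's rule, the transition matrix from $B_a$ to $B_{a'}$ belongs to a finite set depending only on $n$. Decompose each matrix of this set into elementary moves once and for all. Then $B_a$ is joined to $B_{a'}$ by at most $l$ moves, through bases of vectors with $\|v\|_a\le r$, where $l$ and $r$ depend only on $n$. Put $C_0=2nrl$, and apply Lemma \ref{move} once for each move, decreasing the radius of the neighborhood of $X$ by $2nr$ each time.\qed

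From now on, distances and closed neighborhoods in $\Delta_d$ refer to the norm $|y|=\max|y_i|$ unless another one is specified. We move the origin of the coordinates $y$ to the barycenter of $\Delta_d$, and fix $\kappa>0$, independent of $d$, such that the cube $\{|y|\le\kappa d\}$ lies in the interior of $\Delta_d$.

Let $w_i$ be the weight $(1,\dots,1)-ne_i$. For an integer $k\ge0$, each simplex of $F_{kw_i}$ has diameter at most $C_02^k$, and on it the function $y_i$ varies by at most
$$\eta_k=C_02^{-(n-1)k}.$$

\begin{lemma}\label{flat}
If $\tau$ agrees with $F_0$ on the $C_02^k$-neighborhood of a set $X$, then it can be modified inside this neighborhood so as to agree with $F_{kw_i}$ on $X$.
\end{lemma}

\pf Let $X_j$ be the $C_0(2^k-2^j)$-neighborhood of $X$, for $0\le j\le k$. Since $|\cdot|\le2^j\|\cdot\|_{jw_i}$, the set $X_j$ contains the $C_0$-neighborhood of $X_{j+1}$ for $\|\cdot\|_{jw_i}$. So Lemma \ref{step} passes from agreement with $F_{jw_i}$ on $X_j$ to agreement with $F_{(j+1)w_i}$ on $X_{j+1}$.\qed

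\section{Proof of the main Theorem}

Put $m=n-1$, and write $\|\cdot\|$ for the Euclidean norm. Let $K_1,\dots,K_m$ be disjoint closed connected submanifolds of $\RR^n$ of dimension $n-2$. The map
$$\Phi:K_1\times\dots\times K_m\to(S^{n-1})^{m-1},\qquad(p_1,\dots,p_m)\mapsto\Big(\frac{p_i-p_1}{\|p_i-p_1\|}\Big)_{2\le i\le m}$$
has source and target of the same dimension $(n-1)(n-2)$. We call the family \emph{entangled} if $\Phi$ has odd degree. For $n=3$ this degree is the linking number of two circles. In general it is a higher linking number, of the kind studied in \cite{Ko}. The direction of the last coordinate axis will be called \emph{vertical}.

\begin{lemma}\label{link}
For $n\ge3$ there is an entangled family with $K_i\subset\{y_i=0\}$ for all $i$.
\end{lemma}

\pf Suppose that each $K_i$ is a smooth hypersurface of $\{y_i=0\}$, transverse in this hyperplane to the vertical axis. Let $u$ be the upward unit vector. If $\Phi(p)=(u,\dots,u)$, then the points $p_i$ have the same first $m$ coordinates. These must all vanish, so every $p_i$ is on the axis. In the same way, if $(\xi_1,\dots,\xi_m)$ is in the kernel of $d_p\Phi$, then every $\xi_i$ is vertical, hence zero by transversality. So $(u,\dots,u)$ is a regular value. Counting its preimages, we see that the family is entangled as soon as the following holds.

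\smallskip
$(*)$ \emph{On the vertical axis, exactly one point of $K_1$ has an odd number of points of $K_i$ above it for every $i\ge2$.}

\smallskip
For $n=3$, take the unit circles of $\{y_1=0\}$ and $\{y_2=0\}$ with centers $(0,0,0)$ and $(0,0,1)$ respectively. We pass from $n$ to $n+1$ by spinning. Translate the family vertically so that it lies inside a round sphere $\Sigma\subset\{y_n>0\}$ centered on the axis. In $\RR^{n+1}$, with coordinates $(y',s,t)\in\RR^m\times\RR\times\RR$, put
$$K_i'=\{(y',\sqrt{s^2+t^2})\in K_i\}\quad(i\le m),\qquad K_n'=\{s=0,\ (y',t)\in\Sigma\}.$$
These manifolds are disjoint and connected, lie in the required hyperplanes, and are transverse in them to the $t$-axis. For $i\le m$, the manifold $K_i'$ meets this axis in the old points of $K_i$ and in their mirror images. There is one point of $K_n'$ above each old point, and there are two above each mirror image. So $(*)$ is preserved.\qed

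\begin{prop}\label{construction}
For every large $d$ there are a primitive $T$-hypersurface $H$ of degree $d$, an integer $N\ge cd^n$, and manifolds $K_{ij}$ in the interior of $\Delta_d$, for $1\le i\le m$ and $1\le j\le N$, such that
\begin{itemize}
\item the $K_{ij}$ lie in pairwise distinct connected components of $\RR P^n\setminus H$,
\item the family $K_{1j_1},\dots,K_{mj_m}$ is entangled for every choice of $j_1,\dots,j_m$.
\end{itemize}
\end{prop}

\pf Rescale the family of Lemma \ref{link}, and choose $\delta>0$, so that the $3\delta$-neighborhoods of the $K_i$ are disjoint and contained in $\{|y|\le\kappa\}$. Let $X_i$ be the $2\delta d$-neighborhood of the dilate $dK_i$, and let $k$ be the largest integer with $C_02^k\le\delta d/2$. Starting from $F_0$, apply Lemma \ref{flat} to each $X_i$. The modifications take place in disjoint sets, so we obtain a primitive triangulation $\tau$ of $\Delta_d$ which agrees with $F_{kw_i}$ on $X_i$ for every $i$.

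Put $\eta=\eta_k$ and $N=\lfloor\delta d/(5\eta)\rfloor$. Since $2^k\ge cd$, we have $N\ge cd^n$. Let $K_{ij}$ be the translate of $dK_i$ by $5j\eta$ along the $y_i$-axis. It lies in the hyperplane $y_i=5j\eta$. The translation takes place in the $\delta d$-neighborhood of $dK_i$, so the second property follows from the homotopy invariance of the degree.

Give the sign $+$ to the vertices of the $n$-simplices which meet some $K_{ij}$, and the sign $-$ to all other vertices. Then $\varphi=1$ on every $K_{ij}$. The compact sets
$$U_{ij}=X_i\cap\{|y_i-5j\eta|\le2\eta\}$$
are pairwise disjoint and lie in the interior of $\Delta_d$. A simplex meeting $X_i$ has diameter at most $\delta d/2$, and $y_i$ varies on it by at most $\eta$. Hence $U_{ij}$ contains the simplices meeting $K_{ij}$, and all simplices sharing a vertex with one of them. It follows that $\{\varphi>0\}\cap\Delta_d$ is covered by the $U_{ij}$. Each set $\{\varphi>0\}\cap U_{ij}$ is therefore open and closed in $\RR P^n\setminus H$, which proves the first property.\qed

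\begin{lemma}\label{line}
Let $K_1,\dots,K_m$ be an entangled family in a convex open set $U\subset\RR^n$, and let $g:U\to\RR^n$ be continuous and injective. Then some vertical line meets all the sets $g(K_i)$.
\end{lemma}

\pf On the space of pairs of distinct points of $U$, consider the maps to $S^{n-1}$
$$\gamma(p,q)=\frac{q-p}{\|q-p\|},\qquad\gamma_g(p,q)=\frac{g(q)-g(p)}{\|g(q)-g(p)\|}.$$
The first one is a homotopy equivalence, with homotopy inverse $\iota(u)=(o-\varepsilon u,o+\varepsilon u)$, where $o\in U$ and $\varepsilon$ is small. The map $\gamma_g\circ\iota$ is odd, so it has odd degree by Borsuk's theorem. Hence $\gamma_g^*\omega=\gamma^*\omega$, where $\omega$ generates $H^{n-1}(S^{n-1})$.

The degree modulo $2$ of $\Phi$ is the value on the fundamental class of the product of the classes $(p_1,p_i)^*\gamma^*\omega$, for $i\ge2$. So the map $(\gamma_g(p_1,p_i))_{i\ge2}$ also has odd degree. It is therefore surjective, and takes a value all of whose entries are vertical.\qed

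We use the following bound of Warren \cite[Theorem 2]{W}: if $P$ is a real polynomial of degree at most $e$ in $r$ variables, $e\ge1$, then $\{P\ne0\}\subset\RR^r$ has at most $6(2e)^r$ connected components.

\begin{prop}\label{obstruction}
Let $H$ and $N$ be as in Proposition \ref{construction}. If a homeomorphism $h$ of $\RR P^n$ maps $H$ onto the zero set of a real form $F$ of degree $D$, then $N\le CD^2$.
\end{prop}

\pf Let $U$ be the interior of $\Delta_d$. The restriction of $h$ to $U$ lifts to an injective map $U\to S^n$, which omits the antipode of each of its values. Composing it with the stereographic projection from an omitted point, we get an injective continuous map $g:U\to\RR^n$. If $\sigma$ is the inverse of this projection, then
$$f(x)=(1+\|x\|^2)^DF(\sigma(x))$$
is a polynomial of degree at most $2D$. The sets $g(K_{ij})$ lie in pairwise distinct components of $\{f\ne0\}$. Consider the polynomial in $2m$ variables
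$$P(x',t_1,\dots,t_m)=f(x',t_1)\cdots f(x',t_m),\qquad x'\in\RR^m.$$
By Lemma \ref{line}, for each $(j_1,\dots,j_m)$ there is a point $(x',t_1,\dots,t_m)$ with $(x',t_i)\in g(K_{ij_i})$ for all $i$. Along a path in $\{P\ne0\}$, each point $(x',t_i)$ stays in one component of $\{f\neq0\}$. So these $N^m$ points lie in distinct components of $\{P\ne0\}$, and Warren's bound gives
$$N^m\le6(4mD)^{2m}.$$
Hence $N\le CD^2$.\qed

Since $N\ge cd^n$, this proves Theorem \ref{main}.

\section{Proof of Theorem \ref{homotopy}}\label{sec:hom}

An algebraic hypersurface of degree $D$ is swept out by slices with Betti numbers $O(D^{n-1})$. We construct a $T$-hypersurface whose cup product forces much larger slices. The principle of bounding the topology of fibers from below by expansion and cup products is due to Gromov \cite{Gr}. We encode a graph in a cup product as one does for right-angled Artin groups, compare \cite{FKK}.

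The \emph{dual graph} of $\tau$ has the $n$-simplices as vertices, two of them being adjacent if they share a facet. Following Seymour and Thomas \cite{ST}, we call a \emph{$\nu$-haven} of a graph $G$ a rule which assigns to each set $S$ of at most $\nu$ vertices a component $\Gamma(S)$ of $G\setminus S$, in such a way that $\Gamma(S')\subset\Gamma(S)$ whenever $S\subset S'$. Note that
\begin{equation}\label{size}
|\Gamma(S)|>\nu-|S|,
\end{equation}
since otherwise $\Gamma(S\cup\Gamma(S))$ would be defined and empty.

\begin{prop}\label{haven}
For every large $d$ there is a primitive triangulation of $\Delta_d$ whose dual graph has a $\nu$-haven with $\nu\ge cd^n/(\log d)^{n-1}$.
\end{prop}

\pf The construction imitates a butterfly network. Put $\rho=\kappa d/3$, let $k$ be the largest integer with $nkC_02^k\le\rho$, and put $\eta=\eta_k$. Then $2^k\ge cd/\log d$, so $\nu=\lfloor\rho/(16\eta)\rfloor$ has the required size. For $0\le j\le nk$ put
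$$a^j=kw_1+j(e_1-e_2),\qquad X_j=\{|y|\le2\rho-jC_02^k\}.$$
The weights $a^j$ go from $kw_1$ to $kw_2$, and all their entries are at most $k$. By Lemma \ref{flat} there is a primitive triangulation agreeing with $F_{a^0}$ on $X_0$. For $j=0,\dots,nk-1$, modify it inside $X_j$ by Lemma \ref{step}, so that it agrees with $F_{a^{j+1}}$ on $X_{j+1}$. In the final triangulation, every simplex meeting $X_0$ has diameter at most $C_0$ for one of the norms $\|\cdot\|_{a^j}$. One can take $j=0$ if the simplex meets $\partial X_0$, and $j=nk$ if it meets $\{|y|\le\rho\}$.

In the space $y_4=\dots=y_n=0$, for $u,v\in[-\rho,\rho]$, let $P_{uv}$ be the connected union of the three segments
$$I_u=\{u\}\times[-\rho,\rho]\times\{2\rho\},\qquad\{(u,v)\}\times[0,2\rho],\qquad[-\rho,\rho]\times\{v\}\times\{0\}.$$
Fix a simplex, and choose $(u,v)$ uniformly at random. The simplex meets the first segment with probability at most $\eta/(2\rho)$, and the same holds for the third. If it meets $X_0$, its projection to the $(y_1,y_2)$-plane has area at most
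$$C_0^22^{a_1^j+a_2^j}=\eta\,C_02^k\le\eta\rho.$$
So it meets $P_{uv}$ with probability at most $2\eta/\rho$.

Let $S$ be a set of at most $\nu$ simplices of dimension $n$, and let $G$ be the dual graph. Then $P_{uv}$ avoids all simplices of $S$ with probability at least $7/8$. Call $u$ \emph{good} if $P_{uv}$ avoids them for more than half of the values of $v$. At least three quarters of the values of $u$ are good. If $u$ and $u'$ are good, then for some $v$ the connected set $P_{uv}\cup P_{u'v}$ avoids the simplices of $S$.

The $n$-simplices containing a given point form a connected subgraph of $G$. So if a compact connected set avoids the simplices of $S$, all $n$-simplices meeting it lie in one component of $G\setminus S$. When this applies to $I_u$, call this component $\Gamma_u(S)$. We have seen that it is the same for all good $u$, and we define $\Gamma(S)$ to be this common value. If $S\subset S'$, any $u$ which is good for $S'$ is good for $S$, and $\Gamma_u(S')\subset\Gamma_u(S)$.\qed

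Say that a space $M$ \emph{carries} a graph $G$ if there are linearly independent classes $c_\sigma\in H_1(M)$, indexed by the vertices of $G$, such that for every edge $\sigma\sigma'$ some map $S^1\times S^1\to M$ sends the classes of the two factors to $c_\sigma$ and $c_{\sigma'}$. This property is a homotopy invariant.

\begin{prop}\label{carry}
Let $n\ge5$. There is an integer $q$, depending only on $n$, with the following property. If $G$ is the dual graph of a primitive triangulation $\tau$ of $\Delta_d$, with $d\ge2$, and if $d'\ge qd$, then some $T$-hypersurface of degree $d'$ has a component which carries $G$.
\end{prop}

\pf Order the vertices of $\tau$, so that each simplex is identified with a standard one. Fix a piecewise linear embedding of $S^1\times S^1$, with rational vertices, in the interior of the standard $(n-1)$-simplex. Copy it into each interior facet of $\tau$, and assign one of its two factor circles to each of the two adjacent $n$-simplices.

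In each $n$-simplex $\sigma$, join the assigned circles by annuli to a single interior circle $c_\sigma$. Since $n\ge5$, by general position we may take this union of annuli to be an embedded rational polyhedron, which meets $\partial\sigma$ only along the assigned circles. There are at most $3^{n+1}$ possible systems of assigned circles in the standard $n$-simplex, and we make the choice once for each of them.

The tori and annuli form a connected $2$-dimensional polyhedron $Z$ in the interior of $\Delta_d$. For each $\sigma$, project the annuli of $\sigma$ and the adjacent tori onto the circle factor belonging to $\sigma$, and send the rest of $Z$ to the base point. This map $Z\to S^1$ has degree one on $c_\sigma$ and is constant on the other $c_{\sigma'}$. So the classes $c_\sigma$ are independent, and $Z$ carries $G$.

Cut each simplex of $\tau$ by all hyperplanes $\sum\alpha_i\lambda_i=0$, where the $\lambda_i$ are its barycentric coordinates and the $\alpha_i$ are integers with $|\alpha_i|\le C$. These subdivisions match along common faces. As only finitely many models were used, $Z$ is a union of cells for a suitable $C$. In the barycentric subdivision of this cell complex, $Z$ is a full subcomplex, and all vertices lie in $\frac1q\ZZ^n$ for some $q$ depending only on $n$. Dilating by $q$ gives a lattice triangulation of $\Delta_{qd}$. Extend it to $\Delta_{d'}$ by adding the missing vertices of $\Delta_{d'}$ one at a time, coning over the visible boundary faces.

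Give the sign $+$ to the vertices of the dilated polyhedron, still denoted by $Z$, and the sign $-$ to the others. The set $R=\{\varphi\ge0\}\cap\Delta_{d'}$ is a neighborhood of $Z$ in the interior of $\Delta_{d'}$. Each simplex meeting $Z$ is the join of a face in $Z$ with a face having only negative vertices. So $R$ deformation retracts onto $Z$, and $R\setminus Z$ onto $\partial R=\{\varphi=0\}\cap\Delta_{d'}$. Since $2+2<n$, the inclusion $Z\to R$ is homotopic to a map avoiding $Z$, and hence to a map into a component $M$ of $\partial R$. The induced map $H_1(Z)\to H_1(M)$ is injective, so $M$ carries $G$.\qed

\begin{prop}\label{sweep}
Let $M$ be a component of a nonsingular real algebraic hypersurface of degree $D$ in $\RR P^n$. If $M$ carries a graph $G$ having a $\nu$-haven, then $\nu\le CD^{n-1}$.
\end{prop}

\pf For a generic quadratic form $Q$, the function $\mu=Q(x)/\|x\|^2$ is a Morse function on $M$ with distinct critical values. Choose generic numbers $t_0<\dots<t_r$, with $t_0<\min\mu$, $t_r>\max\mu$, and one critical value between any two consecutive ones. Each level $\mu^{-1}(t_j)$ is a union of real components of a nonsingular complete intersection of bidegree $(D,2)$. By the Smith--Thom inequality, its total Betti number is at most that of the complex variety, which is $O(D^{n-1})$. Let $b$ be an integer, $1\le b\le CD^{n-1}$, bounding the first Betti numbers of these levels. We suppose that $\nu>3b$ and derive a contradiction.

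Let $L_j^-$ and $L_j^+$ be the images in $H_1(M)$ of $H_1(\{\mu\le t_j\})$ and $H_1(\{\mu\ge t_j\})$. By the Mayer--Vietoris sequence, $L_j^-\cap L_j^+$ comes from $\mu^{-1}(t_j)$, and $L_{j+1}^-\cap L_j^+$ comes from $\mu^{-1}[t_j,t_{j+1}]$. Thus
\begin{equation}\label{mv}
\dim(L_j^-\cap L_j^+)\le b,\qquad\dim(L_{j+1}^-\cap L_j^+)\le b+1.
\end{equation}
Choose a set $S_j$ of at most $b$ vertices such that the classes $c_\sigma$ with $\sigma\notin S_j$ are independent modulo $L_j^-\cap L_j^+$.

Let $V^\pm\subset H^1(M)$ be the annihilator of $L_j^\pm$. The classes of $V^-$ vanish on $\{\mu\le t_j\}$ and those of $V^+$ vanish on $\{\mu\ge t_j\}$, so the cup product of $V^-$ with $V^+$ is zero. Take an edge $\sigma\sigma'$ of $G\setminus S_j$ and the corresponding map of the torus. Since $V^-+V^+$ is the annihilator of $L_j^-\cap L_j^+$, the pull-backs of $V^-$ and $V^+$ together span $H^1(S^1\times S^1)$. But two nonzero classes on the torus with zero product are equal. Hence one of the two pull-backs is zero, which means that $c_\sigma$ and $c_{\sigma'}$ lie both in $L_j^-$ or both in $L_j^+$.

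No class $c_\sigma$ with $\sigma\notin S_j$ lies in both spaces, and by (\ref{size}) the connected graph $\Gamma(S_j)$ has at least two vertices. So its classes lie either all in $L_j^-$ or all in $L_j^+$. The second case holds for $j=0$, since $L_0^-=0$, and the first holds for $j=r$. Take $j$ such that the classes of $\Gamma(S_j)$ lie in $L_j^+$ and those of $\Gamma(S_{j+1})$ lie in $L_{j+1}^-$. Then the classes of $\Gamma(S_j\cup S_{j+1})$ lie in $L_{j+1}^-\cap L_j^+$. They are independent, and by (\ref{size}) there are more than $\nu-2b\ge b+1$ of them. This contradicts (\ref{mv}).\qed

Apply Proposition \ref{haven} in degree $\lfloor d/q\rfloor$, and then Proposition \ref{carry}. We get a component of a $T$-hypersurface of degree $d$ which carries a graph with a $\nu$-haven, where $\nu\ge cd^n/(\log d)^{n-1}$. By Proposition \ref{sweep}, any homotopy equivalent algebraic component has $CD^{n-1}\ge\nu$. This proves Theorem \ref{homotopy}.

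\section{Proof of Theorem \ref{upper}}\label{sec:up}

We approximate the function $\psi=d\cdot\varphi$ by a polynomial on the unit sphere $S^n\subset\RR^{n+1}$. On the cone over a simplex, write $x=\sum\lambda_v(x)\,v/d$, the sum being over the vertices of the simplex. Extended by zero, the $\lambda_v$ are continuous functions on $\RR^{n+1}$, and
$$\sum\lambda_v(x)=\sum|x_i|,\qquad\psi=\sum s(v)\lambda_v.$$
The determinant of the vertices of an $n$-simplex is a nonzero multiple of $d$. So by Cramer's rule, $\psi$ and all $\lambda_v$ are $\Lambda$-Lipschitz with $\Lambda=Cd^n$. Put
$$\delta=\frac1{100n\Lambda},\qquad\Omega=S^n\cap\{|\psi|\le1/2\}.$$

At a point $x\in\Omega$, the $\lambda_v$ of the positive vertices add up to at least $1/4$, and so do those of the negative vertices. Hence there are a positive vertex $v$ and a negative vertex $w$ with $\lambda_v(x),\lambda_w(x)\ge1/(4n)$. Both functions stay positive within distance $2\delta$ of $x$. There the derivative of $\psi$ along $(v-w)/d$ equals $2$. A partition of unity now gives a smooth vector field $e$ near $\Omega$ such that
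$$\|e(x)\|\le2,\qquad\partial_{e(x)}\psi(x')=2\quad\text{whenever }\|x'-x\|\le\delta.$$
By averaging, we may assume $e(-x)=(-1)^{d+1}e(x)$. The tangent field $\xi=e-\langle e,x\rangle x$ satisfies $\partial_\xi\psi=2-\langle e,x\rangle\psi\ge1$ on $\Omega$. So $\Omega$ is foliated by trajectories of $\xi$, along each of which $\psi$ increases from $-1/2$ to $1/2$.

Let $T_l$ be the Chebyshev polynomial of degree $l$, and put
$$\theta(z)=\gamma\,T_l\Big(1+\frac{\delta^2-\|z\|^2}{16}\Big)^2,$$
where $\gamma$ is chosen so that $\theta$ has integral $1$ over $\{\|z\|\le\delta\}$. We have $\theta\le\gamma$ for $\delta\le\|z\|\le4$, and $\theta\ge\frac\gamma4\exp(cl\delta)$ for $\|z\|\le\delta/2$. Hence $\gamma\le C\delta^{-n-1}\exp(-cl\delta)$.

Let $\chi$ be a fixed smooth radial function, equal to $1$ for $\|x\|\le2$ and to $0$ for $\|x\|\ge3$. The convolution $P=(\chi\psi)*\theta$ is a polynomial of degree at most $4l$, with the same parity as $\psi$. On $S^n$, the domain $\|z\|>\delta$ contributes at most $C\gamma\Lambda$ to $P$ and to its gradient. This is less than $1/100$ for a suitable $l\le Cd^n\log d$. Then $|P-\psi|\le1/50$ on $S^n$. Moreover, for $x\in\Omega$ and almost all $z$ with $\|z\|\le\delta$, homogeneity gives
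$$|\langle x,\nabla\psi(x-z)\rangle|=|\psi(x-z)+\langle z,\nabla\psi(x-z)\rangle|\le\tfrac12+2\Lambda\delta<0.52.$$
Therefore $\partial_\xi P\ge2-1.04-0.02>0$ on $\Omega$.

It follows that $\{P=0\}\cap S^n$ is contained in $\Omega$, is cut out transversally, and meets each trajectory exactly once. Sliding along the trajectories, parametrized by $\psi$, gives an ambient isotopy from $\{\psi=0\}$ to $\{P=0\}$ which commutes with the antipodal map. Multiplying the homogeneous parts of $P$ by powers of $\|x\|^2$ turns it into a form of degree at most $4l$ with the same values on $S^n$. A small perturbation removes its imaginary singular points.\qed

\section{Concluding remarks}

\begin{enumerate}
\item Let $D_n(d)$ be the least integer such that every $T$-hypersurface of degree $d$ in $\RR P^n$ is isotopic to a nonsingular algebraic hypersurface of degree at most $D_n(d)$. For $n\ge3$ and large $d$ we have proved
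$$c\,d^{n/2}\le D_n(d)\le C\,d^n\log d.$$
We do not know the true exponent.

\item The hypersurfaces of Theorem \ref{main} are primitive, so they satisfy all the restrictions of \cite{IS2} and \cite{BLR} in degree $d$. Those of Theorem \ref{homotopy} need not be primitive, because of the subdivision in Proposition \ref{carry}. That proposition is the only place where $n\ge5$ is used.

\item The results of Section 2 also hold for $n=2$, but our obstructions have no counterpart for curves. In particular, nothing is proved here about the real symplectic isotopy problem for curves recalled in \cite{BB2}. We also do not know whether our examples are real parts of pseudoholomorphic hypersurfaces of degree $d$.
\end{enumerate}

\small
\begin{thebibliography}{HPPS}

\bibitem[BB1]{BB1} B. Bertrand and E. Brugall\'e, \emph{A Viro theorem without convexity hypothesis for trigonal curves}, Int. Math. Res. Not. (2006).

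\bibitem[BB2]{BB2} B. Bertrand and E. Brugall\'e, \emph{A non-algebraic patchwork}, Math. Z. 259 (2008), 481--486.

\bibitem[BLR]{BLR} E. Brugall\'e, L. L\'opez de Medrano and J. Rau, \emph{Combinatorial patchworking: back from tropical geometry}, arXiv:2209.14043.

\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[DW]{DW} J. A. De Loera and F. J. Wicklin, \emph{On the need of convexity in patchworking}, Adv. in Appl. Math. 20 (1998), 188--219.

\bibitem[FKK]{FKK} R. Flores, D. Kahrobaei and T. Koberda, \emph{Expanders and right-angled Artin groups}, arXiv:2005.06143.

\bibitem[Gr]{Gr} M. Gromov, \emph{Singularities, expanders and topology of maps}, Parts 1 and 2, Geom. Funct. Anal. 19 (2009), 743--841, and 20 (2010), 416--526.

\bibitem[HPPS]{HPPS} C. Haase, A. Paffenholz, L. C. Piechnik and F. Santos, \emph{Existence of unimodular triangulations -- positive results}, arXiv:1405.1687.

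\bibitem[IS1]{IS1} I. Itenberg and E. Shustin, \emph{Combinatorial patchworking of real pseudo-holomorphic curves}, Turkish J. Math. 26 (2002), 27--51.

\bibitem[IS2]{IS2} I. Itenberg and E. Shustin, \emph{Viro theorem and topology of real and complex combinatorial hypersurfaces}, Israel J. Math. 133 (2003), 189--238.

\bibitem[Ko]{Ko} U. Koschorke, \emph{A generalization of Milnor's $\mu$-invariants to higher-dimensional link maps}, Topology 36 (1997), 301--324.

\bibitem[O1]{O1} S. Yu. Orevkov, \emph{Algebraically unrealizable complex orientations of plane real pseudoholomorphic curves}, Geom. Funct. Anal. 31 (2021), 930--947.

\bibitem[O2]{O2} S. Yu. Orevkov, \emph{On arrangements of plane real quartics with respect to three lines}, arXiv:2607.19457.

\bibitem[ST]{ST} P. D. Seymour and R. Thomas, \emph{Graph searching and a min-max theorem for tree-width}, J. Combin. Theory Ser. B 58 (1993), 22--33.

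\bibitem[St]{St} R. P. Stanley, \emph{Decompositions of rational convex polytopes}, Ann. Discrete Math. 6 (1980), 333--342.

\bibitem[V]{V} O. Viro, \emph{Patchworking real algebraic varieties}, arXiv:math/0611382.

\bibitem[W]{W} H. E. Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans. Amer. Math. Soc. 133 (1968), 167--178.

\end{thebibliography}

\end{document}
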